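# The tunneling exponent of a generic magnetic double well

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the exponential rate of magnetic tunneling for generic smooth potentials, at any field strength. For the compactly supported wells of Fefferman, Shapiro and Weinstein, the splitting and the hopping coefficient equal $\exp(-\lambda S+O(\lambda^{1/2}\log^5\lambda))$ outside a set of couplings $\lambda$ of finite measure. The exponent $S$ is given by an explicit shortest-path formula. For generic mirror-symmetric double wells in any dimension $n\ge2$ and any smooth symmetric magnetic field, the exponent is the ordinary Agmon distance, so it does not depend on the field. The main tool is a Harnack-type inequality for the complex ground state, which holds with overwhelming probability and replaces positivity.

## 1. Introduction

### 1.1 The problem and previous results

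Fefferman, Shapiro and Weinstein [1] study the operators
$$\mathsf H^{(1)}=\big(-i\nabla-\tfrac{b\lambda}{2}x^\perp\big)^2+\lambda^2v,\qquad \mathsf H^{(2)}=\big(-i\nabla-\tfrac{b\lambda}{2}x^\perp\big)^2+\lambda^2(v_L+v_R)$$
on $L^2(\mathbb R^2)$ as $\lambda\to\infty$. Here $v$ is a compactly supported well, $v_L=v(\cdot+d)$ and $v_R=v(\cdot-d)$. The *splitting* $\Delta(\lambda)$ is the difference of the two lowest eigenvalues of $\mathsf H^{(2)}$. The *hopping coefficient* is
$$\rho(\lambda)=\lambda^2\langle\varphi_L,v_L\varphi_R\rangle,\qquad \varphi_L=\hat R^{-d}\varphi,\quad\varphi_R=\hat R^{d}\varphi,$$
where $\varphi$ is the normalized ground state of $\mathsf H^{(1)}$ and $\hat R^uf(x)=e^{ib\lambda x\cdot u^\perp/2}f(x-u)$.

Without a field, the tunneling exponent is the Agmon distance between the wells (Simon [2], Helffer–Sjöstrand [3]). With a field, the ground state is complex and cancellations occur. The best previous results are the following.

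* Helffer and Sjöstrand [4] obtained asymptotics for weak fields under analyticity assumptions.
* For radial $v$, a lower bound was proved in [5], the exponent was found by Helffer and Kachmar [6], and the prefactor by Morin [7]. The field strictly increases the exponent. Erdős [8] and Nakamura [9] proved that the field improves decay under angular analyticity.
* For special nonradial wells, $\Delta$ and $\rho$ can vanish [10], even for a fixed well at infinitely many $\lambda$ [11].
* For general $v$, [1] proves $\Delta,|\rho|\ge\exp(-\lambda^{1+\varepsilon})$ outside a set of $\lambda$ of density zero, if $b$ is small and $|d|$ is large. Fefferman, Kwon, Shapiro and Weinstein [12] treat the different limit $|d|\to\infty$, with $\lambda$ fixed and $b$ small.

The paper [1] asks whether the lower bound can be improved to $e^{-C\lambda}$, whether $b$ can be large, and what the leading term and its dependence on $d$ are in the generic case. It also asks about noncompact wells and three dimensions. We answer these questions for generic potentials, at the level of the exponent.

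### 1.2 Settings and genericity

Let $n\ge2$, $h=1/\lambda$, $A\in C^\infty(\mathbb R^n;\mathbb R^n)$, and
$$H=(-ih\nabla-A)^2+V.$$
We always assume that $V\ge0$ is smooth, that $\liminf_{|x|\to\infty}V>0$, and that $V$ has positive definite Hessian on its zero set $\mathcal M$. The Agmon distance is $D(x,y)=\inf_\gamma\int_\gamma\sqrt V\,|dx|$, over curves from $x$ to $y$. We consider three settings.

**I. Compactly supported wells.** Here $n=2$, $A=\frac b2x^\perp$ with any $b>0$, $V=1+v$ and $\mathcal M=\{0\}$. The well $v\le0$ is supported in a fixed compact, strictly convex set $K\subset\bar B(0,a)$ with $C^1$ boundary, such as a disc. Thus $H=h^2\mathsf H^{(1)}+1$.

**II. Symmetric double wells.** Here $\mathcal M=\{x_-,x_+\}$, and an orthogonal linear involution $\iota$ exchanges the two points. We assume $V\circ\iota=V$ and $\iota^*dA=\pm dA$. We use coordinates in which $\iota$ is diagonal, and write $\mathrm{Fix}$ for its fixed subspace.

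**III. One well.** Here $\mathcal M=\{x_*\}$ and $A$ is arbitrary.

Fix a smooth radial function $\chi\not\equiv0$ supported in the unit ball, with $0\le\chi\le1$. For $k\ge1$ and $x_0\in2^{-k}\mathbb Z^n$, put $w_{k,x_0}(x)=\chi(2^k(x-x_0))$. The corresponding *bump of level $k$* is $W_{k,x_0}=w_{k,x_0}$ in Settings I and III, and $W_{k,x_0}=w_{k,x_0}+w_{k,x_0}\circ\iota$ in Setting II. The bump is *allowed* if $\bar B(x_0,2^{-k})$ avoids $\mathcal M$ and, in Setting I, lies in the interior of $K$.

Given a potential $V_0$ in one of the settings, put
$$V=V_0-\epsilon\sum_{\text{allowed}}\frac{\xi_{k,x_0}}{k!}\,W_{k,x_0},\tag{1.1}$$
with the $\xi_{k,x_0}$ independent and uniform on $[0,1]$. The series converges with all derivatives and vanishes to infinite order on $\mathcal M$, uniformly in $\xi$. Hence for $0<\epsilon\le\epsilon_0(V_0)$ we have $V_0/2\le V\le V_0$, and $V$ belongs to the same setting. The potential $V$ does not depend on $\lambda$.

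A statement holds for **generic** $V$ if it holds almost surely for (1.1), for *every* $V_0$ and *every* $\epsilon\in(0,\epsilon_0(V_0)]$. This is genericity in the spirit of prevalence [13], and it implies density in $C^\infty$.

A set $Z$ of couplings is **thin** if it contains finitely many integers and $|Z\cap[\lambda,\infty)|=O(\lambda^{-j})$ for every $j$. Put $\mathcal R(\lambda)=\lambda^{1/2}\log^5\lambda$.

### 1.3 Results

In Setting I, define
$$m(s)=\int_0^s\sqrt{1+\tfrac{b^2t^2}{4}}\,dt,\qquad S=\min_{p,q\in K}\Big[D(0,p)+m(|2d+q-p|)+D(0,q)\Big].$$

**Theorem 1.** *In Setting I, let $|d|\ge 3a/2$.*

*(a) For every $v$ and all large $\lambda$, both $\Delta$ and $|\rho|$ are at most $\exp(-\lambda S+C\sqrt\lambda)$.*

*(b) For generic $v$ there is a thin set $Z$ such that, as $\lambda\to\infty$ outside $Z$,*
$$\log|\rho(\lambda)|=-\lambda S+O(\mathcal R(\lambda)),\qquad \Delta(\lambda)=(2+o(1))\,|\rho(\lambda)|.$$

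So the field affects the exponent only across the gap between the two supports. If $K$ is the disc of radius $a$, then $0\le S-m(2|d|-2a)\le2a$. Therefore
$$S=b(|d|-a)^2+b^{-1}\log|d|+O(1)\qquad(|d|\to\infty).$$

The radial exponent turns out to be unstable. Let $v_0$ be radial with support $K=\bar B(0,a)$, and let $|d|\ge2a$. By [6, 7], its true exponent is
$$S_{\rm rad}=m(2|d|)-2m(a)+2\int_0^a\sqrt{1+v_0+b^2t^2/4}\,dt .$$
Its generic perturbations have $S\le m(2|d|-2a)+2\int_0^a\sqrt{1+v_0}\,dt$. This is less than $S_{\rm rad}$, because $m$ is convex and $m(0)=0$. An arbitrarily small smooth perturbation therefore increases the splitting by an exponentially large factor.

**Theorem 2.** *In Setting II, let $E_1\le E_2$ be the two lowest eigenvalues of $H$. Put $S_0=D(x_-,x_+)$ and $S_1=2\min_{y\in\mathrm{Fix}}D(x_-,y)$. For generic $V$ there is a thin set $Z$ such that, for large $\lambda\notin Z$,*
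$$-\lambda S_1-C\mathcal R(\lambda)\le\log(E_2-E_1)\le-\lambda S_0+C\sqrt\lambda .$$
*If a minimal Agmon geodesic between the wells meets $\mathrm{Fix}$, then $S_1=S_0$. This is automatic when $\iota$ is a mirror reflection. The exponent is then the Agmon distance, whatever the magnetic field.*

**Theorem 3.** *In Setting III, let $\varphi$ be the normalized ground state of $H$, and fix $y_*\ne x_*$. For generic $V$ there is a thin set $Z$ such that, as $\lambda\to\infty$ outside $Z$,*
$$\log|\varphi(y_*)|=-\lambda D(x_*,y_*)+O(\mathcal R(\lambda)).$$

The upper bounds follow from standard methods. The lower bounds are the new content.

We do not determine prefactors, or the exponent in Theorem 2 when $S_1>S_0$. Radial wells show that Theorem 1(b) cannot hold for every $v$. Whether some bound $e^{-C\lambda}$ holds for every $v$ and most $\lambda$ remains open.

### 1.4 Idea of the proof

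The value $\varphi(y)$ depends analytically on the coefficient of a bump at $x$. Its derivative is essentially $G(y,x)\varphi(x)$, where $G$ is the Green function. An analytic function is rarely much smaller than its derivative. So, with overwhelming probability,
$$|\varphi(y)|\gtrsim e^{-\log^2\lambda}\,|G(y,x)|\,|\varphi(x)|.$$
When $|x-y|\ll\sqrt h$, the field affects only the phase of $G$, to leading order. Iterating along a geodesic gives the Agmon rate.

That scattering under a barrier can undo magnetic localization is an idea from physics, due to Shklovskii, Efros and Khaetskii [14, 15]. Erdős [8] showed that near-analyticity is needed for Gaussian decay at infinity. Specially designed small scatterers dominate the hopping coefficient in [10, 11], and $m$ is the "bridge action" of [11]. Averaging over one coefficient at a time is familiar from the theory of Anderson localization.

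## 2. Deterministic preliminaries

Throughout, $h$ is small, the constants $c,C>0$ do not depend on $h$, and $\nabla^2$ is the Laplacian. We use the scales
$$L=\log(1/h),\qquad r=h^{1/4},\qquad \ell=h^{1/2}/L,\qquad\sigma=2^{-h^{-2}}.$$

We use the standard harmonic approximation [4, 16]. It says that the $j$th eigenvalue of $H$ is $h\mu_j+o(h)$, where the $\mu_j$ are the eigenvalues of the direct sum of the quadratic models at the wells. Each model is a positive definite quadratic Hamiltonian, so its ground state is simple.

Let $N=\#\mathcal M\in\{1,2\}$. It follows that, for some $\mu,c_0>0$, the eigenvalues $E_1,\dots,E_N$ equal $\mu h+o(h)$ and the rest of the spectrum lies above $(\mu+2c_0)h$. This is uniform in $\xi$ by min–max, because $V$ lies between the potentials with $\xi\equiv0$ and $\xi\equiv1$.

Let $\Gamma=\{|z-\mu h|=c_0h\}$ and $\Pi=-\frac1{2\pi i}\oint_\Gamma(H-z)^{-1}dz$. Let $\psi_1,\dots,\psi_N$ be orthonormal eigenfunctions for $E_1,\dots,E_N$, and put
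$$\Psi=(\psi_1,\dots,\psi_N):\mathbb R^n\to\mathbb C^N.$$
In Setting II we choose the gauge so that $\iota^*A=\pm A$. Then $\Psi\circ\iota$ is a constant unitary matrix times $\Psi$ or $\bar\Psi$. In particular, $|\Psi|\circ\iota=|\Psi|$.

For $0<s\le h$, bounded $E$, and $x$ in a compact set, rescaled interior estimates give
$$\sup_{B(x,s)}(|u|+s|\nabla u|)\le Cs^{-n/2}\|u\|_{L^2(B(x,2s))}+C\sup_{B(x,2s)}|(H-E)u|.\tag{2.1}$$

Put $\mu'=\mu+c_0+1$, and let $D_h$ be the Agmon distance of $(V-\mu'h)_+$. On compact sets,
$$D-C\sqrt h\le D_h\le D,\qquad D_h(\mathcal M,x)\ge cr^2\ \text{ if }\operatorname{dist}(x,\mathcal M)\ge r/4.\tag{2.2}$$
Indeed, $\sqrt{(V-\mu'h)_+}\ge(1-\sqrt h)\sqrt V$ outside $N$ balls of radius $Cr$, and each of these balls has $D$-diameter $O(\sqrt h)$. The last inequality follows from nondegeneracy.

A *weight* is a bounded Lipschitz function $\Phi$ with $|\nabla\Phi|^2\le(V-\mu'h)_+$. We regard functions such as $D_h(p,\cdot)$ as weights by truncating them at a large constant.

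**Lemma 2.1.**

*(a) We have $\|e^{D_h(\mathcal M,\cdot)/h}\psi_j\|\le C$. On compact sets, $|\Psi|+|\nabla\Psi|\le h^{-C}e^{-D_h(\mathcal M,\cdot)/h}$.*

*(b) If $N=1$, then $\|e^{\Phi/h}(H-z)^{-1}e^{-\Phi/h}\|\le C/h$ for all weights $\Phi$ and all $z\in\Gamma$.*

*(c) In Setting II, $E_2-E_1\le\exp(-S_0/h+Ch^{-1/2})$.*

*Proof.* Let $\mathcal U=\{V<\mu'h\}$. Near each well, a weight varies by $O(h)$ on $\mathcal U$. Agmon's identity gives
$$\operatorname{Re}\langle e^{2\Phi/h}u,(H-z)u\rangle\ge\int(V-|\nabla\Phi|^2-\operatorname{Re}z)\,e^{2\Phi/h}|u|^2 .$$
If $\operatorname{Re}z\le(\mu'-1)h$, the bracket is at least $h-\mu'h1_{\mathcal U}$. Hence
$$\|e^{\Phi/h}u\|\le C\|e^{\Phi/h}u\|_{L^2(\mathcal U)}+Ch^{-1}\|e^{\Phi/h}(H-z)u\|.\tag{2.3}$$
Together with (2.1), this proves (a).

For (b), normalize $\Phi$ to vanish at the well. Apply (2.3) with $-\Phi$ and $\bar z$ to get $\|e^{-\Phi/h}(H-\bar z)^{-1}1_{\mathcal U}\|\le C/h$. Take the adjoint and insert the result in (2.3).

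For (c), let $\mathcal U_\pm$ be the part of $\mathcal U$ near $x_\pm$. Let $u$ be a normalized ground state of $H+\mu'h1_{\mathcal U_+}$. Its energy $E'$ is $\mu h+o(h)$, as one sees from a harmonic quasimode at $x_-$. For this operator, (2.3) holds with $\mathcal U_-$ in place of $\mathcal U$. So $\|e^{D_h(x_-,\cdot)/h}u\|\le C$, and
$$\|(H-E')u\|\le Ce^{-D_h(x_-,x_+)/h}.$$
The image of $u$ under the symmetry satisfies the same bound and is almost orthogonal to $u$. Thus $H$ has two eigenvalues within $Ce^{-D_h(x_-,x_+)/h}$ of $E'$. Now use (2.2). ∎

The next lemma gives a starting point for our iteration.

**Lemma 2.2.** *For each $x_*\in\mathcal M$ there is a point $x$ with $r\le|x-x_*|\le4r$ and $|\Psi(x)|\ge e^{-C/\sqrt h}$.*

*Proof.* We use a Carleman estimate. Fix $x_1$ with $|x_1-x_*|=4r$. Put $X=x-x_1$ and $\phi=\tau|X|^2/2$, where $\tau\ge1$ is a constant. Write $P=-ih\nabla-A$ and $B_{ik}=\partial_iA_k-\partial_kA_i$. Then
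$$e^{\phi/h}(H-E_j)e^{-\phi/h}=\mathcal S+i\tau\mathcal T,$$
where $\mathcal S=P^2-\tau^2|X|^2+V-E_j$ and $\mathcal T=X\cdot P+P\cdot X$ are symmetric. A direct computation gives
$$\tfrac ih[\mathcal S,\mathcal T]=(2P-BX)^2-|BX|^2+4\tau^2|X|^2-2X\cdot\nabla V.$$
On the ball $|x-x_*|<3r$ we have $r\le|X|\le7r$ and $|\nabla V|\le Cr$. So for a large fixed $\tau$ this operator is at least $r^2$ there. Since $\|(\mathcal S+i\tau\mathcal T)g\|^2\ge\tau\langle g,i[\mathcal S,\mathcal T]g\rangle$, we obtain
$$\|e^{\phi/h}(H-E_j)g\|^2\ge hr^2\|e^{\phi/h}g\|^2$$
for smooth $g$ compactly supported in that ball.

By Lemma 2.1(a) and symmetry, some $\psi_j$ has $L^2$ norm at least $1/2$ on $|x-x_*|\le2r$. Take $g=\chi_1\psi_j$, where the cutoff $\chi_1$ equals one there. By (2.1), $(H-E_j)g=[H,\chi_1]\psi_j$ is bounded by $h^{-C}\sup_{r\le|x-x_*|\le4r}|\psi_j|$. Since $0\le\phi/h\le C/\sqrt h$ on the ball, the lemma follows. ∎

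Minimizing curves for $D$ exist, since $D$ is a proper length metric. Away from $\mathcal M$ they are smooth geodesics of $V\,dx^2$. We will also use that $\sqrt V$ is locally Lipschitz.

**Lemma 2.3.** *Minimizing curves from $\mathcal M$ to points of a compact set have bounded Euclidean length. In Setting I, every minimizing curve from $0$ to a point of $K$ lies in the interior of $K$, except possibly for its endpoint.*

*Proof.* These curves stay in a compact set, on which $D(\mathcal M,\cdot)\le CV$. Along such a curve, the Euclidean arclength derivative of $D(\mathcal M,\cdot)$ is $\sqrt V$. So the derivative of $\sqrt{D(\mathcal M,\cdot)}$ is at least $c$, which bounds the length.

In Setting I, consider the first time the curve meets $\partial K$. Its velocity is tangent to $\partial K$ or points outward. By strict convexity, the ray in that direction never meets $K$ again. This ray is a geodesic, because $V=1$ and $\nabla V=0$ on it. By uniqueness for the geodesic equation, any continuation of the curve follows the ray. So the curve must end there. ∎

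## 3. The probabilistic step

We need an elementary form of Cartan's estimate for logarithmic derivatives.

**Lemma 3.1.** *Let $F$ be holomorphic on $|t|<4$ with $|F|\le1$. Let $T\ge1$ be an integer and $0<\eta<1$. Outside a subset of $[0,1]$ of measure at most $\eta$,*
$$|F'(t)|\le3T^2\eta^{-1}\big(|F(t)|+2^{-T}\big).$$

*Proof.* Let $F_T$ be the Taylor polynomial of degree $T$. On $[0,1]$, both $|F-F_T|$ and $|F'-F_T'|$ are at most $2^{-T}$. If $F_T\equiv0$ we are done. Otherwise remove the points within $\eta/(2T)$ of a root of $F_T$. At the remaining points, $|F_T'/F_T|\le2T^2/\eta$. ∎

Fix a large ball $B_*$ centered at $0$. We require that it contain, well inside it, the set $K$ (Setting I), or the minimizing curves from $\mathcal M$ to the set $\mathrm{Fix}$ (Setting II), or those from $x_*$ to $y_*$ (Setting III). It can be chosen independently of $\xi$, since $V_0/2\le V\le V_0$.

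Define two levels $k_1,k_2$ by
$$\delta:=2^{-k_1}\in(h^6/2,h^6],\qquad k_2=\lceil h^{-1/2}L^4\rceil .$$
Since $\log k_1!\asymp L\log L$, the number $k_1!$ exceeds every fixed power of $1/h$, while each fixed power of $k_1!$ is less than $e^{L^2}$. Let $Y=\delta\mathbb Z^n\cap B_*$, with the point $y_*$ added in Setting III.

Write $\partial_W$ for the derivative at $s=0$ under $V\mapsto V+sW$. Differentiating the contour integral gives $\|\partial_W\Pi\|\le C/h$ for a bump $W$, and
$$u_j^W:=-(\partial_W\Pi)\psi_j=(H-E_j)^{-1}(1-\Pi)W\psi_j .$$
Put $\mathbf u^W=(u_1^W,\dots,u_N^W)$.

In Setting II, let $\operatorname{spr}(W)\ge0$ be the difference of the two eigenvalues of the matrix $(\langle\psi_i,W\psi_j\rangle)$.

In Setting I, write $\varphi=\psi_1$ and $E=E_1$. Put $G_E=((-ih\nabla-A)^2+1-E)^{-1}$ and $\mathcal K_E=\hat R^{2d}G_E$. Since $\varphi=-G_Ev\varphi$,
$$\varrho:=h^2\rho=-\langle v\varphi,\mathcal K_Ev\varphi\rangle=-\operatorname{tr}(\Pi v\mathcal K_Ev).\tag{3.1}$$

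**Proposition 3.2.** *With probability $1-O(h^\infty)$, the following hold for all allowed bumps centered in $B_*$.*

* **(G1)** *If $W$ has level $k_1$ and $y\in Y$, then $|\mathbf u^W(y)|\le e^{L^2}(|\Psi(y)|+\sigma)$.*
* **(G2)** *In Setting II, if $W$ has level $k\in\{k_1,k_2\}$, then $\operatorname{spr}(W)\le(k!)^3(E_2-E_1+\sigma)$.*
* **(G3)** *In Setting I, if $W,W'$ have level $k_1$, then $|\partial_W\partial_{W'}\varrho|\le e^{L^2}(|\varrho|+\sigma)$.*

*Proof.* Let $W$ have level $k\in\{k_1,k_2\}$. Fix all coefficients except the coefficient $t$ of $W$, and write $\partial=\partial_W=-(k!/\epsilon)\,d/dt$.

For complex $|t|<4$ we have $\|H_t-H_0\|=O(h^\infty)$. So $\Pi_t$ is holomorphic, $\|\Pi_t-\Pi_0\|=O(h^\infty)$, and $\|H_t^j\Pi_t\|\le C_j$ for each $j$. By interior elliptic regularity, $\Pi_t$ is also holomorphic as a map $L^2\to C(\bar B_*)$, with norm at most $h^{-C}$. All these bounds are uniform in the fixed coefficients.

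Let $F(t)$ be holomorphic and bounded by $h^{-C}$. By Lemma 3.1 with $T=\lceil h^{-2}\rceil$ and $\eta=1/k!$,
$$|\partial F|\le h^{-C'}(k!)^2(|F|+\sigma)\tag{3.2}$$
except with conditional probability at most $1/k!$. We apply this to at most $2^{Ck}$ pairs $(W,F)$ at level $k$. The total failure probability is $2^{Ck}/k!=O(h^\infty)$.

Let $(f_i)$ be an orthonormal basis of $\operatorname{Ran}\Pi_0$. For real $t$, each unit vector of $\operatorname{Ran}\Pi_t$ has the form $\Pi_tf$ with $f\in\operatorname{Ran}\Pi_0$ and $\|f\|\le2$.

*(G1).* Take $F=(\Pi_tf_i)(y)$. For real $t$ we have $|F|\le|\Psi(y)|$. If $\psi_j=\Pi f$, then
$$(\partial\Pi)\psi_j=(\partial\Pi)f-\Pi(\partial\Pi)f.$$
At $y$, the first term is controlled by (3.2). The second is at most $Ch^{-1}|\Psi(y)|$.

*(G2).* Put $\bar E=\frac12\operatorname{tr}H\Pi$ and $X=(H-\bar E)\Pi$. Take $F=\langle f_i,Xf_j\rangle$. For real $t$ we have $\|X\|=(E_2-E_1)/2$. Differentiating $X=\Pi X\Pi$ and using $\Pi(\partial\Pi)\Pi=0$ gives
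$$\partial X=(\partial\Pi)X+X\,\partial\Pi+\Pi(W-\partial\bar E)\Pi .$$
The first two terms have norm at most $Ch^{-1}(E_2-E_1)$. Hence (3.2) bounds the norm of the last term by $h^{-C}(k!)^2(E_2-E_1+\sigma)$. That norm is at least $\operatorname{spr}(W)/2$.

*(G3).* The trace formula in (3.1), with $E=\operatorname{tr}H\Pi$, is holomorphic and bounded under complex perturbations $sW+s'W'$ with $|s|,|s'|\le h^2$. So (3.2) applies to $F=\partial_{W'}\varrho$ in the coefficient of $W$. It also applies to $F=\varrho$ in the coefficient of $W'$. Combine the two inequalities. ∎

Let $Z=Z(\xi)$ be the set of large $\lambda=1/h$ for which one of (G1)–(G3) fails. By Fubini, $\mathbb E\int_Z\lambda^j\,d\lambda<\infty$ for every $j$. Together with the Borel–Cantelli lemma, this shows that $Z$ is almost surely thin.

The rest of the paper is deterministic. We fix such a $\xi$ and assume that $1/h\notin Z$. Constants may depend on $V$.

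## 4. A Harnack inequality and the proof of Theorem 3

Call $x_0\in\delta\mathbb Z^n$ *tame* if $|\Psi(x)-\Psi(x_0)|\le h|\Psi(x_0)|$ whenever $|x-x_0|\le\delta$. In Setting II, $\iota x_0$ is then tame too.

**Lemma 4.1.** *Let $x\in B_*$ and $|\Psi(x)|\ge\exp(-h^{-3/2})$. Then there is a tame point $x_0$ with $|x_0-x|\le h^2$ and $|\Psi(x_0)|\ge\frac12|\Psi(x)|$.*

*Proof.* Let $x_1$ maximize $|\Psi(x')|e^{-|x'-x|/h^4}$ over $x'\in\bar B(x,1)$. Then $|\Psi(x_1)|\ge|\Psi(x)|$. Since $|\Psi|\le h^{-C}$, we have $|x_1-x|\le h^2/2$.

By maximality, $|\Psi|\le e^2|\Psi(x_1)|$ on $B(x_1,2h^4)$. By (2.1), $|\nabla\Psi|\le Ch^{-4}|\Psi(x_1)|$ on $B(x_1,h^4)$. As $\delta\le h^6$, a lattice point nearest to $x_1$ has the required properties. ∎

Next we compute the response to one bump, at distances below the magnetic length.

**Lemma 4.2.** *Let $x_0\in B_*$ be tame, with $\operatorname{dist}(x_0,\mathcal M)\ge r/2$. Put $w=w_{k_1,x_0}$ and $\kappa=\sqrt{V(x_0)}$. Let $s=|y-x_0|\in[\ell/2,20n\ell]$, and let $Q$ be the cube with center $x_0$ and half-side $3s$. Suppose that either $W=w$, or, in Setting II, $W=w+w\circ\iota$ with $w\circ\iota=0$ on $Q$. Then, uniformly,*
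$$\mathbf u^W(y)=e^{i\vartheta}g\,\big(\Psi(x_0)+o(1)|\Psi(x_0)|\big).$$
*Here $\vartheta$ is real, and the number $g\ge h^Ce^{-\kappa s/h}$ depends only on $h,\kappa,s$.*

*Proof.* Put $M=|\Psi(x_0)|$, fix $j$, and write $u=u_j^W$. Then
$$(H-E_j)u=W\psi_j-\Pi W\psi_j,\qquad\|u\|\le CM/h.$$
By (2.1), (2.2) and Lemma 2.1(a), on $Q$ we have
$$|u|\le h^{-C}M,\qquad|\Pi W\psi_j|\le|\Psi|\,\|W\psi_j\|\le Me^{-c/\sqrt h}.\tag{4.1}$$

*Step 1: the radial gauge.* Let
$$\theta(x)=\int_0^1A(x_0+t(x-x_0))\cdot(x-x_0)\,dt,\qquad\tilde A=A-\nabla\theta.$$
Then $\tilde A(x)\cdot(x-x_0)=0$. On $Q$ we have $|\tilde A|\le C\ell$ and $|\operatorname{div}\tilde A|\le C$. Put $\tilde H=e^{-i\theta/h}He^{i\theta/h}$.

The function $g_\kappa=(-h^2\nabla^2+\kappa^2)^{-1}w$ is positive and radial about $x_0$. So $\tilde A\cdot\nabla g_\kappa=0$, and
$$(\tilde H-E_j)g_\kappa=w+\mathsf e\,g_\kappa,\qquad\mathsf e=|\tilde A|^2+ih\operatorname{div}\tilde A+V-E_j-\kappa^2 .$$
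Since $\kappa\ge cr$ and $\sqrt V$ is Lipschitz, both $|\mathsf e|$ and $|V-E_j-\kappa^2|$ are at most $C_1\kappa\ell$ on $Q$. Define $\kappa'>0$ by $\kappa'^2=\kappa^2-C_1\kappa\ell$. Then $0\le\kappa-\kappa'\le C_1\ell=o(\kappa)$.

*Step 2: comparison.* Put $\zeta=e^{-i\theta/h}u-\psi_j(x_0)g_\kappa$ and $\mathcal L=-h^2\nabla^2+\kappa'^2$. Kato's inequality [17, Theorem X.33] gives, in distributions,
$$(-h^2\nabla^2+V-E_j)|\zeta|\le|(\tilde H-E_j)\zeta|.$$
By tameness, $|e^{-i\theta/h}\psi_j-\psi_j(x_0)|\le ChM$ on the support of $w$. Therefore, on $Q$,
$$\mathcal L|\zeta|\le M\big[Chw+(\kappa^2-\kappa'^2)g_\kappa+e^{-c/\sqrt h}\big].$$
We have $\mathcal Lg_{\kappa'}=w$ and $\mathcal L(g_{\kappa'}-g_\kappa)=(\kappa^2-\kappa'^2)g_\kappa$, with $g_{\kappa'}\ge g_\kappa$. The function
$$\beta(x)=2e^{-3\kappa's/h}\sum_{i=1}^n\cosh\big(\kappa'(x-x_0)_i/h\big)$$
satisfies $\mathcal L\beta=0$, and $\beta\ge1$ on $\partial Q$. By (4.1), $|\zeta|\le h^{-C}M$ on $\partial Q$. The maximum principle now gives, on $Q$,
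$$|\zeta|\le M\big[Chg_{\kappa'}+(g_{\kappa'}-g_\kappa)+\kappa'^{-2}e^{-c/\sqrt h}+h^{-C}\beta\big].\tag{4.2}$$

*Step 3: evaluation at $y$.* The kernel of $(-\nabla^2+k^2)^{-1}$ at distance $s$ is asymptotic to $c_nk^{(n-3)/2}s^{(1-n)/2}e^{-ks}$ as $ks\to\infty$. In our situation,
$$ch^{-1/4}/L\le\kappa s/h\le Ch^{-1/2}/L,\qquad(\kappa-\kappa')s/h\le C/L^2 .$$
Hence $g:=g_\kappa(y)\ge h^Ce^{-\kappa s/h}$ and $g_{\kappa'}(y)=(1+o(1))g$. Also $\beta(y)\le2ne^{-2\kappa's/h}$. So every term in the bracket in (4.2) is $o(g)$ at $y$. The lemma follows with $\vartheta=\theta(y)/h$. ∎

**Proposition 4.3.** *Let $\gamma$ be a curve of Euclidean length at most $C$ in $B_*$, from a well $x_*$ to a point $y\in Y$ with $|y-x_*|\ge c$. Assume the following.*

* *It stays at distance at least $c$ from $\partial B_*$ and from any other well.*
* *In Setting I, it lies in $K$ at distance at least $ch$ from $\partial K$.*
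* *In Setting II, it stays at distance at least $11n\ell$ from $\mathrm{Fix}$.*

*Then*
$$|\Psi(y)|\ge\exp\Big(-\frac1h\int_\gamma\sqrt V\,|dx|-Ch^{-1/2}L^3\Big).$$

*Proof.* Let $y_0$ be the point given by Lemma 2.2. Join it, inside the shell $r\le|x-x_*|\le4r$, to the last point of $\gamma$ at distance $r$ from $x_*$. Then follow $\gamma$. Since $n\ge2$, this can be done while adding at most $Cr$ to the Euclidean length and $Cr^2$ to the Agmon length.

As long as $|y_i-y|>2\ell$, let $y_{i+1}$ be the first later point of the new curve at distance $\ell$ from $y_i$. This stops at an index $I\le C/\ell$, with $\ell<|y_I-y|\le2\ell$. Replace $y_1,\dots,y_I$ by nearest points of $Y$, and put $y_{I+1}=y$. Since $\sqrt V$ is Lipschitz,
$$\sum_{i=0}^I\sqrt{V(y_i)}\,|y_{i+1}-y_i|\le\int_\gamma\sqrt V\,|dx|+C\sqrt h .$$

Suppose that $|\Psi(y_i)|\ge\exp(-h^{-3/2})$. Lemma 4.1 gives a tame point within $h^2$ of $y_i$. Its bump is allowed. In Setting II, the reflected half of the bump misses the cube of Lemma 4.2. That lemma and (G1) at $y_{i+1}$ give the Harnack inequality
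$$|\Psi(y_{i+1})|\ge e^{-2L^2}\exp\Big(-\frac{\sqrt{V(y_i)}\,|y_{i+1}-y_i|}{h}\Big)\,|\Psi(y_i)|,\tag{4.3}$$
the term $\sigma$ being negligible.

By induction, all the $|\Psi(y_i)|$ are at least $e^{-C/h}$, so (4.3) applies at every step. Multiply these inequalities and use $(I+1)L^2\le Ch^{-1/2}L^3$. ∎

**Proof of Theorem 3.** The upper bound follows from Lemma 2.1(a) and (2.2). For the lower bound, apply Proposition 4.3 to a minimizing curve from $x_*$ to $y_*$. Its Euclidean length is finite by Lemma 2.3. ∎

## 5. Proof of Theorem 2

The upper bound is Lemma 2.1(c). We prove the lower bound by finding a bump with large $\operatorname{spr}(W)$ and applying (G2).

Take a minimizing curve from $\mathcal M$ to $\mathrm{Fix}$. It has Agmon length $S_1/2$. Stop it when its distance to $\mathrm{Fix}$ first equals $12n\ell$, and join it to a nearest point of $Y$. Proposition 4.3 and Lemma 4.1 give a tame point $x_0$ with $\operatorname{dist}(x_0,\mathrm{Fix})=12n\ell+O(h^2)$ and
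$$M:=|\Psi(x_0)|\ge\exp\big(-S_1/(2h)-Ch^{-1/2}L^3\big).$$

Put $w=w_{k_1,x_0}$, $W=w+w\circ\iota$, $\alpha=\Psi(x_0)$ and $\alpha'=\Psi(\iota x_0)$. Both vectors have norm $M$. By tameness,
$$\langle\psi_i,W\psi_j\rangle=\big[\bar\alpha_i\alpha_j+\bar\alpha'_i\alpha'_j+O(hM^2)\big]\textstyle\int w .$$
The sum of the two rank-one matrices has eigenvalues $M^2\pm|\langle\alpha,\alpha'\rangle|$.

*Case 1: $|\langle\alpha,\alpha'\rangle|\ge M^2/2$.* Then $\operatorname{spr}(W)\ge\frac12M^2\int w\ge h^CM^2$. The lower bound follows from (G2) at level $k_1$.

*Case 2: $|\langle\alpha,\alpha'\rangle|<M^2/2$.* Let $y\in Y$ be the orthogonal projection of $x_0$ onto $\mathrm{Fix}$. Apply Lemma 4.2 separately to $w$ and to $w\circ\iota$. The two values of $g$ agree, so
$$\mathbf u^W(y)=g\big(e^{i\vartheta}\alpha+e^{i\vartheta'}\alpha'+o(M)\big).$$
In the present case, $|e^{i\vartheta}\alpha+e^{i\vartheta'}\alpha'|\ge M$. Hence (G1) gives
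$$|\Psi(y)|\ge\exp\big(-S_1/(2h)-Ch^{-1/2}L^3\big).$$

Now use the bump $W'=2w_{k_2,y}$ of level $k_2$ centered at $y$. Since $D(\mathcal M,y)\ge S_1/2$, Lemma 2.1(a) shows that on its support
$$|\Psi-\Psi(y)|\le2^{-k_2}\exp\big(-S_1/(2h)+Ch^{-1/2}\big)\le h|\Psi(y)| .$$
So the matrix of $W'$ has rank one up to a relative error $O(h)$. It follows that $\operatorname{spr}(W')\ge c\,2^{-nk_2}|\Psi(y)|^2$. Since $\log k_2!\le Ch^{-1/2}L^5$, the lower bound follows from (G2) at level $k_2$.

Finally, $D(x_-,y)=D(x_+,y)$ for $y\in\mathrm{Fix}$. So $S_1=S_0$ whenever a minimal geodesic meets $\mathrm{Fix}$. ∎

## 6. Proof of Theorem 1

For $x,y\in K$, put
$$\mathfrak m(x,y)=m(|2d+y-x|),\qquad J(x,y)=D(0,x)+\mathfrak m(x,y)+D(0,y).$$
Thus $S=\min J$. Note that $|2d+y-x|\ge a$.

### 6.1 The Landau kernel and the upper bound for $\rho$

The Laplace transform of the Landau heat kernel (see [1, 11]) shows that $\mathcal K_E$ has kernel $e^{i\Theta(x,y)/h}\Lambda_E(|2d+y-x|)$. Here $\Theta$ is a real polynomial, and
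$$\Lambda_E(s)=\frac b{4\pi h^2}\int_0^\infty\frac{e^{tE/h}}{\sinh bt}\exp\Big[-\frac1h\Big(t+\frac{bs^2}4\coth bt\Big)\Big]dt .$$
The phase has a unique nondegenerate minimum, at $\sinh bt=bs/2$, with value $m(s)$. For real $E=O(h)$, Laplace's method gives the following bounds, uniformly on $K\times K$:
$$|\partial_E^j\mathcal K_E|\le h^{-C}e^{-\mathfrak m/h}\ \ (j\le2),\qquad|\mathcal K_E|\ge e^{-\mathfrak m/h},\qquad|\nabla_{x,y}\mathcal K_E|\le Ch^{-1}|\mathcal K_E|.\tag{6.1}$$
By (3.1), (2.2) and Lemma 2.1(a), for every $v$ and all small $h$,
$$|\varrho|\le\exp(-S/h+Ch^{-1/2}).\tag{6.2}$$

### 6.2 A geometric lemma

Each bump added to $v$ appears in both wells. The next lemma shows that only one of the two copies matters.

**Lemma 6.1.** *There is $c>0$ with the following property. If $p,q\in K$ and $J(p,q)\le S+c$, then for all $x,y\in K$,*
$$D(0,q)+D(q,x)+\mathfrak m(x,y)+D(0,y)\ge S+c,$$
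$$D(0,x)+\mathfrak m(x,y)+D(y,p)+D(0,p)\ge S+c.$$

*Proof.* By compactness, it suffices to show that both left sides exceed $S$ when $(p,q)$ minimizes $J$.

Let $e=2d+q-p$. The function $D(0,\cdot)$ is 1-Lipschitz, while $m'(|e|)>1$. So moving $p$ in direction $e$, or $q$ in direction $-e$, strictly decreases $J$. Hence $p,q\in\partial K$, and the outer normal $\nu$ satisfies $e\cdot\nu(p)\ge0\ge e\cdot\nu(q)$.

Also $p\ne q$, since otherwise $J(0,0)<J(p,q)$. Strict convexity gives $(q-p)\cdot\nu(p)<0<(q-p)\cdot\nu(q)$. So every minimizer satisfies
$$d\cdot\nu(p)>0>d\cdot\nu(q).\tag{6.3}$$

The first left side in the lemma is at least $J(x,y)\ge S$. Suppose it equals $S$. Then $(x,y)$ is a minimizer, and $q$ lies on a minimizing curve from $0$ to $x$. Lemma 2.3 forces $q=x$. This contradicts (6.3), applied to $(p,q)$ and to $(x,y)$. The second inequality is proved in the same way. ∎

### 6.3 The lower bound for $\rho$

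We find two bumps for which the mixed derivative of $\varrho$ is large, and then apply (G3).

*Step 1: choice of the bumps.* We use a penalization, as in Ekeland's principle. Let $(p,q)$ minimize
$$(1-\sqrt h)\big(D_h(0,x)+D_h(0,y)\big)+\mathfrak m(x,y)$$
on $K\times K$. As in Lemma 6.1, $p,q\in\partial K$. By (2.2), $J(p,q)\le S+C\sqrt h$. Minimality and the triangle inequality give
$$\mathfrak m(x,y)\ge\mathfrak m(p,q)-(1-\sqrt h)\big(D_h(p,x)+D_h(q,y)\big)\qquad(x,y\in K).\tag{6.4}$$

Take a minimizing curve from $0$ to $p$ and dilate it by the factor $1-h$. By Lemma 2.3 and convexity, the new curve stays at distance at least $ch$ from $\partial K$. Its Agmon length is $D(0,p)+O(h)$. Join its endpoint to a nearest point of $Y$, and apply Proposition 4.3 and Lemma 4.1. Do the same for $q$.

We obtain tame points $x_1=p+O(h)$ and $x_2=q+O(h)$ whose bumps $w_1,w_2$ of level $k_1$ are allowed. With $M_i=|\varphi(x_i)|$, we have
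$$\mathcal A:=M_1M_2\,e^{-\mathfrak m(p,q)/h}\ge\exp\big(-S/h-Ch^{-1/2}L^3\big).\tag{6.5}$$

*Step 2: the mixed derivative.* For small real $s=(s_1,s_2)$, let $\Pi_s$ and $E_s$ correspond to $v_s=v+s_1w_1+s_2w_2$. Put
$$\phi_s=\Pi_s\varphi,\qquad f_s=v_s\phi_s,\qquad n_s=\|\phi_s\|^2=\langle\varphi,\phi_s\rangle .$$
Then $\varrho_s=-n_s^{-1}\langle f_s,\mathcal K_{E_s}f_s\rangle$. Write $\partial_i=\partial/\partial s_i$. Unless a subscript $s$ is shown, everything is evaluated at $s=0$.

Introduce the weights
$$\Phi_0=D_h(0,\cdot),\qquad\Phi_1=D_h(0,p)+D_h(p,\cdot),\qquad\Phi_2=D_h(0,q)+D_h(q,\cdot).$$
For $i=1,2$ we have $\Phi_i\ge\max(\Phi_0,c)$, and $\Phi_i=\Phi_0+O(h)$ on the support of $w_i$.

Write $g\prec\Phi$ if $\|e^{\Phi/h}g\|\le h^{-C}$. Then $\varphi\prec\Phi_0$. Each relation $\prec\Phi$ is preserved by bounded multipliers and, by Lemma 2.1(b), by $(H-z)^{-1}$ for $z\in\Gamma$. Moreover, $g\prec\Phi_0$ implies $w_ig\prec\Phi_i$. Differentiating the contour integral for $\Pi_s$ therefore gives
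$$\partial_i\phi,\ \ \partial_if,\ \ \partial_1\partial_2\phi,\ \ \partial_1\partial_2f\ \prec\ \Phi_i\qquad(i=1,2).$$
In particular, the first and mixed derivatives of $n_s$ are $O(e^{-c/h})$. The same holds for $E_s$, because $\partial_iE_s=n_s^{-1}\langle\phi_s,w_i\phi_s\rangle$.

If $g\prec\Phi$ and $g'\prec\Phi'$ are supported in $K$, then (6.1) gives
$$|\langle g,\partial_E^j\mathcal K_E\,g'\rangle|\le h^{-C}\exp\Big(-\frac1h\min_{x,y\in K}\big[\Phi(x)+\mathfrak m(x,y)+\Phi'(y)\big]\Big).$$
Expand $\partial_1\partial_2\varrho$ by the Leibniz rule. A term in which a derivative falls on $n_s$ or $E_s$ is $O(e^{-(S+c)/h})$. By Lemma 6.1 and (2.2), so is a term in which $\partial_2$ falls on the left factor $f_s$, or $\partial_1$ falls on the right factor. Only one term remains:
$$\partial_1\partial_2\varrho=-\langle\partial_1f,\mathcal K_E\,\partial_2f\rangle+O(e^{-(S+c)/h}).\tag{6.6}$$

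*Step 3: the main term.* We have
$$\partial_if=w_i\varphi+v\,\partial_i\phi,\qquad\partial_i\phi=\frac1{2\pi i}\oint_\Gamma(H-z)^{-1}w_i\varphi\,\frac{dz}{E-z}.$$
By tameness and Lemma 2.1(b),
$$\|e^{D_h(p,\cdot)/h}w_1\varphi\|\le CM_1,\qquad\|e^{D_h(p,\cdot)/h}\partial_1\phi\|\le CM_1/h.$$

The function $v$ is smooth and supported in $K$, so it vanishes to infinite order on $\partial K$. Thus $|v(x)|\le C_j|x-p|^j$ for every $j$. Also $D_h(p,x)\ge c|x-p|$ on $K$. It follows that $\sup_K|v|\,e^{-D_h(p,\cdot)/\sqrt h}=O(h^\infty)$, and hence
$$\int_K|v\,\partial_1\phi|\,e^{(1-\sqrt h)D_h(p,\cdot)/h}=O(h^\infty)M_1 .$$
The same estimates hold at $q$. Using (6.1) and (6.4), we conclude that
$$\langle\partial_1f,\mathcal K_E\,\partial_2f\rangle=\langle w_1\varphi,\mathcal K_E\,w_2\varphi\rangle+O(h^\infty)\mathcal A .$$

On the supports of the two bumps, $\varphi$ and the kernel of $\mathcal K_E$ are constant up to relative errors $O(h)$. This follows from tameness and (6.1). So the first term on the right has modulus at least $h^C\mathcal A$.

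By (6.5), the error in (6.6) is negligible, and $|\partial_1\partial_2\varrho|\ge h^C\mathcal A$. Now (G3) gives
$$|\varrho|\ge\exp\big(-S/h-Ch^{-1/2}L^3\big).\tag{6.7}$$

### 6.4 From hopping to splitting

This is the usual two-state reduction, as in [3, 5, 7]. It holds for every $v$ and all small $h$.

Let $\mathbf H=h^2\mathsf H^{(2)}+1$, and let $\boldsymbol\Pi$ be the spectral projection for its two lowest eigenvalues. By the harmonic approximation, the rest of its spectrum is at distance at least $ch$ from $E$. We have
$$(\mathbf H-E)\varphi_L=v_R\varphi_L,\qquad(\mathbf H-E)\varphi_R=v_L\varphi_R .$$

Put $S'=\max(S-a,\,m(a))$. Since $D(0,\cdot)\le a$ on $K$, both $D(0,x)+\mathfrak m(x,y)$ and $\mathfrak m(x,y)+D(0,y)$ are at least $S'$. The identity $\varphi=-G_Ev\varphi$ then shows that $|\varphi_L|$ on $K+d$ and $|\varphi_R|$ on $K-d$ are at most
$$\eta:=\exp(-S'/h+Ch^{-1/2}).$$
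Hence $\|(1-\boldsymbol\Pi)\varphi_L\|$ and $\|(1-\boldsymbol\Pi)\varphi_R\|$ are at most $C\eta/h$.

The vectors $\boldsymbol\Pi\varphi_L,\boldsymbol\Pi\varphi_R$ therefore have Gram matrix $I+o(1)$. On these vectors, the form $\mathbf H-E$ has matrix
$$\begin{pmatrix}0&\varrho\\ \bar\varrho&0\end{pmatrix}+O(\eta^2/h).$$
Since $2S'\ge S-a+m(a)>S$, we obtain
$$h^2\Delta=(2+o(1))|\varrho|+O(e^{-(S+c)/h}).$$
Together with (6.2), this proves part (a). Together with (6.2) and (6.7), it proves part (b). ∎

## References

1. C. L. Fefferman, J. Shapiro, M. I. Weinstein, *Magnetic double-wells: lower bounds on tunneling*, with an appendix by T. Shpigel, arXiv:2511.13470.
2. B. Simon, *Semiclassical analysis of low lying eigenvalues, II. Tunneling*, Ann. of Math. 120 (1984), 89–118.
3. B. Helffer, J. Sjöstrand, *Multiple wells in the semi-classical limit I*, Comm. Partial Differential Equations 9 (1984), 337–408.
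4. B. Helffer, J. Sjöstrand, *Effet tunnel pour l'équation de Schrödinger avec champ magnétique*, Ann. Scuola Norm. Sup. Pisa (4) 14 (1987), 625–657.
5. C. L. Fefferman, J. Shapiro, M. I. Weinstein, *Lower bound on quantum tunneling for strong magnetic fields*, SIAM J. Math. Anal. 54 (2022), 1105–1130.
6. B. Helffer, A. Kachmar, *Quantum tunneling in deep potential wells and strong magnetic field revisited*, arXiv:2208.13030.
7. L. Morin, *Tunneling effect between radial electric wells in a homogeneous magnetic field*, arXiv:2309.15713.
8. L. Erdős, *Gaussian decay of the magnetic eigenfunctions*, Geom. Funct. Anal. 6 (1996), 231–248.
9. S. Nakamura, *Tunneling estimates for magnetic Schrödinger operators*, Comm. Math. Phys. 200 (1999), 25–34.
10. C. L. Fefferman, J. Shapiro, M. I. Weinstein, *Magnetic double-wells: absence of tunneling*, arXiv:2509.02857.
11. K. Buck, C. L. Fefferman, J. Gómez-Serrano, A. Hayat, J. Shapiro, M. I. Weinstein, *Double-wells in a strong magnetic field: absence of tunneling for infinitely many values of the coupling constant*, arXiv:2609.21078.
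12. C. L. Fefferman, S.-Y. Kwon, J. Shapiro, M. I. Weinstein, *Average lower bound on magnetic double-well tunneling with asymptotically large well separation*, arXiv:2610.26637.
13. B. R. Hunt, T. Sauer, J. A. Yorke, *Prevalence: a translation-invariant "almost every" on infinite-dimensional spaces*, Bull. Amer. Math. Soc. 27 (1992), 217–238.
14. B. I. Shklovskii, A. L. Efros, *Tunnel transparency of disordered systems in a magnetic field*, Sov. Phys. JETP 57 (1983), 470.
15. A. V. Khaetskii, B. I. Shklovskii, *Anomalous electron tunneling in a magnetic field near a surface*, Sov. Phys. JETP 58 (1983), 421.
16. H. Matsumoto, *Semiclassical asymptotics of eigenvalues for Schrödinger operators with magnetic fields*, J. Funct. Anal. 129 (1995), 168–190.
17. M. Reed, B. Simon, *Methods of Modern Mathematical Physics II*, Academic Press, 1975.
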